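\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Cb}{\overline{\mathcal{C}}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sD}{\mathscr{D}}

\begin{document}
\title[The 2D Calder\'on problem]{Uniqueness for the 2D Calder\'on problem with form bounded potentials and complex $H^1$ conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniqueness is proved in the two dimensional inverse boundary value problem for $-\Delta+q$, where $q$ is any complex distribution whose relative form bound is zero, or merely smaller than an absolute constant. In particular, the Cauchy data determine potentials in $L^p$ for every $p>1$, which removes the restriction $p>4/3$ of Bl\aa sten, Tzou and Wang. They also determine potentials in $L\log L$, measures in the Kato class and distributions in $H^s$, $s>-1$. Uniqueness is also obtained for bounded complex conductivities in the scaling critical space $H^1$.
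\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. We study the inverse boundary value problem for the equation
\begin{equation}
-\Delta u+qu=0\quad\text{in }\Omega. \label{S}
\end{equation}

The question is whether the Cauchy data of the solutions determine the complex potential $q$. For regular potentials it was answered by Bukhgeim \cite{Bu}, who introduced solutions with a quadratic holomorphic phase. His theorem was extended to $q\in L^p$, $p>2$, by Bl\aa sten, Imanuvilov and Yamamoto \cite{BIY}, and to $p>4/3$ by Bl\aa sten, Tzou and Wang \cite{BTW}. The latter is the best result for general potentials that we know of. For $p>1$, Lakshtanov and Vainberg \cite{LV} gave a reconstruction under a genericity condition. The direct problem, however, makes sense for all $p>1$, and indeed for many measures and distributions: it is enough that $q$ be form bounded relative to $-\Delta$ with a small bound. Is this also enough for the inverse problem? Uniqueness at such low regularity is known when $q$ comes from a positive conductivity \cite{N,BU,AP,NRT}, but those proofs depend on positivity.

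The difficulty is a dispersive one. Let $U(t)=e^{it\pa_x\pa_y}$. As Astala, Faraco and Rogers \cite{AFR} observed, Bukhgeim's solutions measure to leading order the Schr\"odinger wave $U(t)q$ at a small time $t$. This is an awkward quantity when $q\notin L^2$. The group is unbounded on $L^p$, and its kernel has size $1/t$, so all errors are magnified by $1/t$.

The same unboundedness is the obstacle to solving the cubic Schr\"odinger equation in $L^p$. Zhou \cite{Z} and Hyakuna \cite{H} overcame it by taking the group off the rough function, that is, by estimating $U(-t)u(t)$ instead of $u(t)$, and by using the factorization $U(t)=M_tD_t\mathcal FM_t$ to turn the nonlinear term into a convolution. Our treatment of (\ref{S}) also uses this factorization. First we move the group from $q$ to the Cauchy kernel and work with $q*U(t)[1/z]$. Like the homogeneous data in \cite{CW} and \cite[Section 4.2]{H}, the function $1/z$ is not square integrable but has a bounded evolution. Our main observation is that \emph{this evolution is a product of two harmonic functions}, so that it is accessible from the boundary. Secondly, the factorization turns the error terms into convolutions, which can be averaged using conservation of the $L^2$ norm.

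Averaging over the parameters of exponential solutions is an idea of Haberman and Tataru \cite{HT}, and averages of Bukhgeim's solutions appear in \cite{LTV}. The use of $\dot H^{\pm1/2}$ for $\pb$-equations with $L^2$ coefficients comes from \cite{NRT}.

We fix some notation. We write $z=x+iy$ and $\pa=(\pa_x-i\pa_y)/2$, so that $\Delta=4\pa\pb$. The disc $\{|z|<r\}$ is $\D_r$, the $L^p(\R^2)$ norm is $\|\cdot\|_p$, and $\langle\cdot,\cdot\rangle$ is the bilinear pairing. The Fourier transform is $\mathcal Ff(\xi)=\int e^{-i(x\xi_1+y\xi_2)}f$. The Cauchy transforms
\[
\Ca f=\frac1{\pi z}*f,\qquad \Cb f=\frac1{\pi\bar z}*f
\]
invert $\pb$ and $\pa$. We let $\M$ be the Banach space of functions $a$ for which
\[
\|a\|_\M=\sup\{\|au\|_2:\|u\|_{H^1}\le1\}<\infty.
\]
In Sections 1--3, $C$ denotes an absolute constant.

\begin{defn}
A distribution $q$ on $\R^2$ is \emph{form bounded} if there are $\beta,\lambda>0$ such that
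\begin{equation}
|\langle q,|u|^2\rangle|\le\beta\left(\|\nabla u\|_2^2+\lambda^2\|u\|_2^2\right),\qquad u\in C_0^\infty(\R^2). \label{form}
\end{equation}
Its \emph{relative bound} $\beta(q)$ is the infimum of those $\beta$ for which some $\lambda$ exists.

By polarization, multiplication by such a $q$ is bounded from $H^1$ to $H^{-1}$. If $\operatorname{supp}q\subset\overline\Omega$, then $\langle qu,v\rangle$ depends only on $u|_\Omega$ and $v|_\Omega$, because an $H^1$ function vanishing on $\Omega$ lies in $H^1_0(\R^2\setminus\overline\Omega)$. Thus
\[
B_q(u,v)=\int_\Omega\nabla u\cdot\nabla v+\langle qu,v\rangle
\]
is defined on $H^1(\Omega)$. The set of \emph{Cauchy data} is
\[
CD(q)=\{(u|_{\pa\Omega},B_q(u,\cdot)):u\in H^1(\Omega),\ B_q(u,\cdot)=0\text{ on }H^1_0(\Omega)\}.
\]
\end{defn}

When the Dirichlet problem is uniquely solvable, $CD(q)$ is the graph of the Dirichlet-to-Neumann map. Our main result is the following.

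\begin{thm}\label{main}
There is an absolute constant $\beta_0>0$ with the following property. Let $q_1,q_2$ be complex form bounded distributions supported in $\overline\Omega$, with $\beta(q_j)<\beta_0$. If $CD(q_1)=CD(q_2)$, then $q_1=q_2$.
\end{thm}

\begin{rem}
The hypothesis does not restrict the size of the potentials. It holds on the whole linear space $\{\beta(q)=0\}$ of infinitesimally form bounded distributions. It also allows critical singularities $c|z|^{-2}(\log|z|)^{-2}$ at the origin with $|c|$ small. Adding a constant on $\Omega$ does not change $\beta(q)$, so the theorem holds at any fixed energy.
\end{rem}

In terms of concrete spaces we obtain:

\begin{cor}\label{classes}
Let $q_1,q_2$ be supported in $\overline\Omega$, and let each be a finite sum of compactly supported terms of the following types:
\begin{enumerate}
\item functions in $L^p$, $p>1$, or more generally in $L\log L$;
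\item distributions in $H^s$, $s>-1$, or more generally in $W^{-1,r}$, $2<r<\infty$;
\item complex measures $\nu$ in the Kato class, that is,
\[
\lim_{r\to0}\ \sup_z\int_{|z-w|<r}\log\frac1{|z-w|}\,d|\nu|(w)=0.
\]
\end{enumerate}
If $CD(q_1)=CD(q_2)$, then $q_1=q_2$.
\end{cor}

The ranges of $p$ and $s$ cannot be enlarged in this setting, since $B_q$ is not defined on $H^1(\Omega)$ for general $q\in L^1$ or $q\in H^{-1}$.

We also treat the equation $\operatorname{div}(\gamma\nabla u)=0$, whose Dirichlet-to-Neumann map we denote by $\Lambda_\gamma$. For real $\gamma$, uniqueness holds in $L^\infty$ \cite{AP}. For complex $\gamma$, Francini \cite{F} treated regular conductivities with small imaginary part. The best result we know of that assumes neither smallness nor a piecewise structure is due to Lakshtanov, Tejero and Vainberg \cite{LTV}, and requires $\gamma$ to be Lipschitz. We reach the scaling critical Sobolev space.

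\begin{thm}\label{cond}
Let $\gamma_1,\gamma_2\in H^1(\Omega)\cap L^\infty(\Omega)$ be complex valued, with $\operatorname{Re}\gamma_j\ge c>0$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{thm}

Potentials with a large relative bound, and complex conductivities that are only bounded, are not covered by our arguments.

We end this section with the spaces in which the solutions are constructed. For $\tau\ge1$ and $z_0=x_0+iy_0$ we put
\begin{gather*}
t=\frac1{2\tau},\qquad \Phi=\varphi+i\psi=\frac\tau2(z-z_0)^2,\\
E=e^{\Phi-\bar\Phi}=e^{i(x-x_0)(y-y_0)/t},\qquad \rho=(\tau+\tau^2|z-z_0|^2)^{1/2}.
\end{gather*}
By scaling,
\begin{equation}
\rho\ge\tau^{1/2},\qquad \|\rho^{-1}\|_4=C\tau^{-3/4},\qquad \|\nabla\rho^{-1/2}\|_4=C. \label{rho}
\end{equation}

\begin{defn}
Let $Z$ be the Banach space with norm
\[
\|g\|_Z=\|g\|_{4/3}+\|\rho^{-1/2}g\|_2.
\]
On $Z$ we also use the norm
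\[
\|g\|_W=\|g\|_{\dot H^{-1/2}}+\|\rho^{-1/2}g\|_2.
\]
The same symbols are used for pairs. For $g=(g_1,g_2)\in Z^2$ we define
\[
\sP g=e^\Phi\Ca g_1+e^{\bar\Phi}\Cb g_2,\qquad
\sD g=\pa(e^\Phi g_1)+\pb(e^{\bar\Phi}g_2).
\]
Thus $\pa\pb\sP g=\sD g$.
\end{defn}

\begin{lem}\label{embed}
Let $g\in Z$, and let $v=\Ca g$ or $v=\Cb g$. Then $\|g\|_W\le C\|g\|_Z$ and
\begin{equation}
\|v\|_4+\|v\|_{\dot H^{1/2}}+\|\rho^{-1/2}\nabla v\|_2\le C\|g\|_W. \label{emb1}
\end{equation}
In particular, $\sP$ maps $Z^2$ into $H^1_{loc}$. If $a\in\M$ is supported in $\D_3$, then $\|a\|_2\le C\|a\|_\M$ and
\begin{equation}
\|av\|_Z\le C\|a\|_\M\|g\|_W. \label{emb2}
\end{equation}
\end{lem}

\begin{proof}
We have $L^{4/3}\subset\dot H^{-1/2}$ and $\dot H^{1/2}\subset L^4$, and the Cauchy transforms map $\dot H^{-1/2}$ to $\dot H^{1/2}$. Up to a translation, a dilation and a constant factor, $\rho^{-1}$ is the $A_2$ weight $(1+|z|^2)^{-1/2}$. So the singular integral $g\mapsto\nabla v$ is bounded on $L^2(\rho^{-1})$, uniformly in $\tau$ and $z_0$. This gives (\ref{emb1}).

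Take $\zeta\in C_0^\infty$ equal to $1$ on $\D_3$. Then $\|a\|_2=\|a\zeta\|_2\le C\|a\|_\M$ and $\|av\|_{4/3}\le\|a\|_2\|v\|_4$. By (\ref{rho}) and (\ref{emb1}),
\[
\|\rho^{-1/2}av\|_2\le\|a\|_\M\|\zeta\rho^{-1/2}v\|_{H^1}\le C\|a\|_\M\|g\|_W.\qedhere
\]
\end{proof}

\section{Key Lemmata}
\subsection{Factorization of $U(t)$ and an averaged estimate}
The operator $U(t)$ has symbol $e^{-it\xi_1\xi_2}$ and kernel $(2\pi t)^{-1}e^{ixy/t}$. Hence
\begin{equation}
(U(t)f)(z_0)=\frac\tau\pi\int Ef,\qquad U(t)=M_tD_t\mathcal FM_t, \label{fact}
\end{equation}
where $M_tf=e^{ixy/t}f$ and $(D_tf)(x,y)=(2\pi t)^{-1}f(y/t,x/t)$.

\begin{lem}\label{average}
If $a\in L^2$ has compact support, then
\[
\tau\int_{\D_1}\left(\|Ea\|_W^2+\|\bar Ea\|_W^2\right)dz_0\le C\|a\|_2^2,
\]
where $dz_0$ is area measure.
\end{lem}

\begin{proof}
By (\ref{fact}),
\[
|\mathcal F(Ea)(\xi)|=\left|(\mathcal FM_ta)\left(\xi_1+\frac{y_0}t,\xi_2+\frac{x_0}t\right)\right|
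=2\pi t\,|(U(t)a)(x_0+t\xi_2,y_0+t\xi_1)|.
\]
Therefore both parts of the norm are controlled by convolutions:
\[
\|Ea\|_{\dot H^{-1/2}}^2=Ct\left(\frac1{|z|}*|U(t)a|^2\right)(z_0),\qquad
\|\rho^{-1/2}a\|_2^2\le2t\left(\frac1{|z|}*|a|^2\right)(z_0).
\]
We integrate in $z_0$, using $\int_{\D_1}|z-z_0|^{-1}dz_0\le2\pi$ and $\|U(t)a\|_2=\|a\|_2$. Finally, $\|\bar Ea\|_W=\|E\bar a\|_W$.
\end{proof}

\subsection{The evolution of the Cauchy kernel}
Define
\[
h(z)=\tau\int_{z-z_0}^{\bar z-\bar z_0}e^{-\tau s^2/2}\,ds.
\]
Then $\pa h=-\tau e^{-\Phi}$ and $\pb h=\tau e^{-\bar\Phi}$, so $h$ is harmonic.

\begin{lem}\label{hlem}
We have $|e^\Phi h|\le C\tau^{1/2}$ and $e^\Phi h=(U(t)[1/z])(\cdot-z_0)$. Consequently, for every compactly supported distribution $V$,
\begin{equation}
\langle Ve^\Phi,h\rangle=-\pi\,(U(t)\Ca V)(z_0). \label{mainterm}
\end{equation}
Moreover, if $f\in(Z\cap L^1)^2$ and $\sD f$ has compact support, then
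\begin{equation}
\langle\sD f,h\rangle=\tau\left(\int f_1-\int f_2\right). \label{flux}
\end{equation}
\end{lem}

\begin{proof}
For the first two assertions we may take $z_0=0$. Integration along the vertical segment gives
\[
|e^\Phi h|\le\tau e^{-\tau y^2/2}\int_{-|y|}^{|y|}e^{\tau s^2/2}ds\le C\tau^{1/2}.
\]
Since $\pb(e^\Phi h)=\tau E=\pi U(t)\delta_0=\pb\,U(t)[1/z]$, the difference $e^\Phi h-U(t)[1/z]$ is entire. It belongs to $H^{-1}+L^\infty$, because $1/z$ does and because the Fourier transform of $(U(t)-1)[1/z]$ is bounded by $C\min(t|\xi|,|\xi|^{-1})$. Convolving with a radial bump, we see that the difference is bounded, hence constant. It is odd, so it vanishes. As $U(t)[1/z]$ is odd, (\ref{mainterm}) follows.

For (\ref{flux}), test $\sD f$ against $\zeta(z/r)h$, where $\zeta\in C_0^\infty$ equals $1$ near $0$, and let $r\to\infty$. The terms in which $\zeta$ is differentiated are $O(r^{-1}\tau^{1/2}\|f\|_1)$. The others converge to the right hand side of (\ref{flux}).
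\end{proof}

The range of $\sP$ contains nonzero harmonic functions, and we need to keep track of them. Fix a real $\eta\in C_0^\infty(\R)$ with $\int\eta=(2\pi)^{-1/2}$, and set
\[
\kappa=\tau\,\eta(\tau^{1/2}(y-y_0))\,(e^{-\Phi},e^{-\bar\Phi}).
\]
This is a pair of Schwartz functions. From $\pa+\pb=\pa_x$, the identity $\int_\R e^{-(x+iy)^2/2}dx=\sqrt{2\pi}$ and scaling, we get
\begin{equation}
\sD\kappa=0,\qquad\int\kappa_1=1,\qquad\|\kappa\|_Z=C\tau^{1/4}. \label{kappa}
\end{equation}

\begin{lem}\label{liouville}
Let $d\in H^1$ have compact support. Then $d\in\sP(Z^2)$. If $f\in(Z\cap L^1)^2$ and $\sD f=\pa\pb d$, then
\[
d=\sP\left(f-\kappa\int f_1\right).
\]
\end{lem}

\begin{proof}
We have $d=\sP k$ with $k=(\pb(e^{-\Phi}d),0)\in(Z\cap L^1)^2$. Put $g=f-\kappa\int f_1-k$. Then $\sD g=0$ and $\int g_1=0$, so $\int g_2=0$ by (\ref{flux}). We must show that the harmonic function $u=\sP g$ is zero. The function
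\[
A=e^{-\Phi}\pa u=\tau(z-z_0)\Ca g_1+\left(\pa\Ca g_1+\bar Eg_2\right)
\]
is entire. Here $\Ca g_1\in L^4$, and the expression in the last parentheses is in $L^{4/3}$. Taking means over unit discs gives $A=o(|z|)$, so $A$ is constant.

For almost every $r$, the mean of $(z-z_0)\Ca g_1$ over the circle $|z-z_0|=r$ equals $\pi^{-1}\int_{|z-z_0|<r}g_1$, which tends to $0$ as $r\to\infty$. Taking means over large discs centred at $z_0$, we find $A=0$. In the same way $\pb u=0$. Thus $u$ is constant, and $e^{-\varphi}u\in L^4$ forces $u=0$.
\end{proof}

\subsection{A weighted divergence equation}
The next lemma inverts $\sD$ by means of the harmonic oscillator.

\begin{lem}\label{Rlem}
There is a linear map $R$, defined on compactly supported $F\in L^1\cap H^{-1}$ and with values in $(Z\cap L^1)^2$, such that $\sD RF=e^\varphi F$ and
\begin{align}
\|RF\|_Z&\le C\left(\|\rho^{-1/2}F\|_1+\|\rho^{-1/2}F\|_{H^{-1}}\right), \label{R1}\\
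\|RF\|_Z&\le C\tau^{-3/4}\|F\|_2, \label{R2}\\
\|RF\|_1&\le C\|\rho^{-1}F\|_1. \label{R3}
\end{align}
\end{lem}

\begin{proof}
By mollification it suffices to treat $F\in C_0^\infty$, and we may take $z_0=0$. Let $H=-\Delta+\tau^2|z|^2$. Then $\theta=-H^{-1}F$ is a Schwartz function. Put $G=\nabla\theta-\theta\nabla\varphi$. Since $\Delta\varphi=0$ and $|\nabla\varphi|=\tau|z|$, we have $\operatorname{div}(e^\varphi G)=-e^\varphi H\theta=e^\varphi F$. Hence
\[
RF=\left(e^{-i\psi}(G_1+iG_2),\ e^{i\psi}(G_1-iG_2)\right)
\]
satisfies $\sD RF=e^\varphi F$ and $|RF|\le C(|\nabla\theta|+\rho|\theta|)$.

We begin with $L^2$ bounds. The quadratic form $Q$ of $H$ satisfies $Q(f)\ge2\tau\|f\|_2^2$, so $Q(f)$ is comparable to $\|\nabla f\|_2^2+\|\rho f\|_2^2$. Let $m=\rho^{-1/2}$ or $m=\rho$. Then $|\nabla m|\le\frac12\tau^{1/2}m$, and therefore
\[
-\operatorname{Re}\int mF\,\overline{m\theta}=Q(m\theta)-\|\theta\nabla m\|_2^2\ge\frac78Q(m\theta).
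\]
It follows that
\begin{equation}
\|mRF\|_2\le CQ(m\theta)^{1/2}\le C\min\left(\|mF\|_{H^{-1}},\|\rho^{-1}mF\|_2\right). \label{RL2}
\end{equation}
By (\ref{rho}) and H\"older's inequality, $\|RF\|_Z\le C\tau^{-3/4}\|\rho RF\|_2$. So the case $m=\rho$ proves (\ref{R2}).

In view of the case $m=\rho^{-1/2}$, both (\ref{R1}) and (\ref{R3}) will follow from
\begin{equation}
\|RF\|_p\le C\|\rho^{-\sigma}F\|_1,\qquad p\in\{1,4/3\},\quad\sigma=\frac2p-1. \label{RLp}
\end{equation}
This estimate is scale invariant, so let $\tau=1$. Since $\sigma\in\{1,1/2\}$,
\[
H\rho^{-\sigma}=\left(|z|^2+\frac{\sigma(2-\sigma|z|^2)}{(1+|z|^2)^2}\right)\rho^{-\sigma}\ge C^{-1}\rho^{2-\sigma}.
\]
We test Kato's inequality $H|\theta|\le|F|$ against $\rho^{-\sigma}$ and then use the equation. This gives
\begin{equation}
\|\rho^{2-\sigma}\theta\|_1+\|\rho^{-\sigma}\Delta\theta\|_1\le C\|\rho^{-\sigma}F\|_1. \label{kato}
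\end{equation}
As $p<2$, on a disc $B$ of radius $r$ we have the interior estimate
\[
\|\nabla\theta\|_{L^p(B)}+r^{-1}\|\theta\|_{L^p(B)}\le Cr^\sigma\left(\|\Delta\theta\|_{L^1(2B)}+r^{-2}\|\theta\|_{L^1(2B)}\right).
\]
Cover the plane by discs $B_j$ with centres $z_j$ and radii $1/\rho(z_j)$ such that the discs $2B_j$ have bounded overlap. On $2B_j$ the weight $\rho$ is comparable to $\rho(z_j)$. Summing over $j$ and using (\ref{kato}), we obtain (\ref{RLp}).
\end{proof}

\subsection{Decomposition of the potential}
We use the following part of the characterization of form bounded distributions by Maz'ya and Verbitsky.

\begin{lem}[{\cite[Section 4]{MV}}]\label{MVlem}
If multiplication by a distribution $V$ is bounded from $H^1(\R^2)$ to $H^{-1}(\R^2)$, then the components of $\nabla(1-\Delta)^{-1}V$ belong to $\M$.
\end{lem}

\begin{cor}\label{decomp}
Let $V$ be form bounded and supported in $\D_1$. Let $\beta>\beta(V)$ and $\varepsilon>0$. Then there are $a,b\in\M$ and $c_1,c_2\in C_0^\infty$, all supported in $\D_3$, such that
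\begin{equation}
V=\pb b+c_1=\pa a+c_2, \label{dec}
\end{equation}
\[
\|a\|_\M+\|b\|_\M\le C\beta,\qquad\|a\|_2+\|b\|_2\le\varepsilon.
\]
\end{cor}

\begin{proof}
Write $\|\cdot\|_{op}$ for the operator norm from $H^1$ to $H^{-1}$. Fix $\chi\in C_0^\infty(\D_3)$ equal to $1$ near $\overline{\D_2}$.

Let $Y$ be form bounded and supported in $\overline{\D_2}$. Then $Y=Y\chi\in H^{-1}$, so $\Gamma=(1-\Delta)^{-1}Y\in H^1$. Since $\pb(\Ca Y+4\pa\Gamma)=\Gamma\in L^4$, the function $\Ca Y+4\pa\Gamma$ is locally bounded. Lemma \ref{MVlem} now shows that $\chi\Ca Y\in\M$. The closed graph theorem and ellipticity of $\pb$ give, respectively,
\begin{equation}
\|\chi\Ca Y\|_\M\le C\|Y\|_{op},\qquad\|\chi\Ca Y\|_2\le C\|Y\|_{H^{-1}}. \label{cg}
\end{equation}
The same holds for $\Cb$.

Let $V_n$ be standard mollifications of $V$, supported in $\D_2$. Then $V_n\to V$ in $H^{-1}$. We claim that
\begin{equation}
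\limsup_{n\to\infty}\|V-V_n\|_{op}\le8\beta. \label{moll}
\end{equation}
Take $\lambda$ as in (\ref{form}), and let $P$ be the Fourier projection onto $|\xi|\le\lambda$. Polarization gives $\|(1-P)V(1-P)\|_{op}\le4\beta$. The remaining part $PV+VP-PVP$ of the operator $V$ is compact, because $V=\chi V\chi$ and $\chi P$ is compact on $H^1$. The operator $V_n$ is an average of conjugates of $V$ by small translations. Such conjugation preserves norms, and on a compact operator it is norm continuous. This proves (\ref{moll}).

For large $n$, put $Y=V-V_n$, $b=\chi\Ca Y$ and $a=\chi\Cb Y$. Then (\ref{dec}) holds with
\[
c_1=V_n-(\pb\chi)\Ca Y,\qquad c_2=V_n-(\pa\chi)\Cb Y.
\]
These functions are smooth, since $\nabla\chi=0$ near the support of $Y$. The bounds follow from (\ref{cg}) and (\ref{moll}).
\end{proof}

\begin{rem}
For $V\in L^p$, $p>1$, Lemma \ref{MVlem} is not needed. In that case $a,b\to0$ in some $L^r$ with $r>2$, and $L^r\subset\M$.
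\end{rem}

\section{Proof of the main uniqueness result}
\subsection{Bilinear estimates}
Let $V$ be decomposed as in Corollary \ref{decomp}. We set
\[
\mu=\|a\|_\M+\|b\|_\M,\qquad\ell=\|c_1\|_\infty+\|c_2\|_\infty,
\]
\[
N=N(\tau,z_0)=\|\bar Ea\|_W+\|Eb\|_W+\ell\tau^{-3/4}.
\]

\begin{prop}\label{bilinear}
There are $s\in(Z\cap L^1)^2$ and a linear map $K:Z^2\to(Z\cap L^1)^2$ such that
\[
\sD s=Ve^\Phi,\qquad\sD Kg=V\sP g,
\]
and
\begin{gather}
\|Kg\|_Z\le C(\mu+\ell\tau^{-3/4})\|g\|_W, \label{K1}\\
\left|\int(Kg)_1\right|+\left|\int(Kg)_2\right|\le CN\|g\|_W, \label{K2}\\
\|s\|_W+\tau^{1/4}\left|\int s_1\right|\le CN. \label{K3}
\end{gather}
\end{prop}

\begin{proof}
Let $v=\Ca g_1$ and $w=\Cb g_2$. We use the first form of (\ref{dec}) against $e^\Phi$ and the second against $e^{\bar\Phi}$, so that no factor $\tau$ arises from differentiating the phase:
\begin{align*}
Ve^\Phi v&=\pb(e^{\bar\Phi}Ebv)+e^\Phi(c_1v-bg_1),\\
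Ve^{\bar\Phi}w&=\pa(e^\Phi\bar Eaw)+e^{\bar\Phi}(c_2w-ag_2).
\end{align*}
The product rule holds by density, since $v,w\in H^1_{loc}$. Thus $\sD Kg=V\sP g$ if we define
\begin{gather*}
Kg=(\bar Eaw,\,Ebv)-RF+RF',\\
F=e^{i\psi}bg_1+e^{-i\psi}ag_2,\qquad F'=e^{i\psi}c_1v+e^{-i\psi}c_2w.
\end{gather*}
We estimate the three terms in turn.

The first term has compact support, and its $Z$ norm is at most $C\mu\|g\|_W$ by (\ref{emb2}). By (\ref{emb1}) and the duality of $\dot H^{\pm1/2}$,
\[
\left|\int\bar Eaw\right|+\left|\int Ebv\right|\le CN\|g\|_W.
\]

Multiplication by $a$ or $b$ maps $L^2$ to $L^1$, and by duality to $H^{-1}$, with norm at most $C\mu$. We apply this to the $L^2$ functions $e^{i\psi}\rho^{-1/2}g_1$ and $e^{-i\psi}\rho^{-1/2}g_2$. Then (\ref{R1}) gives $\|RF\|_Z\le C\mu\|g\|_W$. By (\ref{R3}),
\[
\|RF\|_1\le C\left(\|\rho^{-1/2}a\|_2+\|\rho^{-1/2}b\|_2\right)\|\rho^{-1/2}g\|_2\le CN\|g\|_W.
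\]

For the last term, $\|F'\|_2+\|F'\|_{4/3}\le C\ell\|g\|_W$. So (\ref{R2}), (\ref{R3}) and (\ref{rho}) give
\[
\|RF'\|_Z+\|RF'\|_1\le C\ell\tau^{-3/4}\|g\|_W.
\]
This proves (\ref{K1}) and (\ref{K2}).

Finally, put $s=(0,Eb)+R(e^{i\psi}c_1)$. Then $\sD s=Ve^\Phi$, and $\|s\|_W\le CN$ by (\ref{R2}). Since $\rho\ge\tau|z-z_0|$, (\ref{R3}) gives $|\int s_1|\le C\|\rho^{-1}c_1\|_1\le C\ell\tau^{-1}$. This proves (\ref{K3}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The scaling $q\mapsto r^2q(r\,\cdot)$ preserves the relative bound, so we may assume $\overline\Omega\subset\D_1$. Put $V_j=q_j/4$ and $V=V_1-V_2$.

Fix $\varepsilon>0$. Apply Corollary \ref{decomp} to $V_j$ with $\beta=\beta_0$, and let $s^j,K^j,N_j,\ell_j$ be the objects of Section 3.1. The numbers $\ell_j$ depend on $\varepsilon$, but not on $\tau$ or $z_0$. For $N=N_1+N_2$, Lemma \ref{average} therefore gives
\begin{equation}
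\limsup_{\tau\to\infty}\int_{\D_1}\tau N^2\,dz_0\le C\varepsilon^2. \label{Nav}
\end{equation}
By (\ref{K1}) and Lemma \ref{embed}, we can choose the absolute constant $\beta_0$ so that, for all large $\tau$ and all $z_0$, the operators $K^j$ have norm at most $1/2$ with respect to both $\|\cdot\|_Z$ and $\|\cdot\|_W$.

\medskip
\noindent\textit{Step 1: a solution for $q_1$.}
The equation $g=s^1+K^1g$ has a solution $g\in Z^2$, and $\|g\|_W\le2\|s^1\|_W\le CN$. The function $u=e^\Phi+\sP g\in H^1_{loc}$ satisfies $\pa\pb u=\sD g=V_1u$ in the plane.

Since $CD(q_1)=CD(q_2)$, there is $d\in H^1_0(\Omega)$ such that $B_{q_2}(u+d,\cdot)=B_{q_1}(u,\cdot)$ on $H^1(\Omega)$. Extending $d$ by zero, we get
\begin{equation}
\pa\pb d=V_2(u+d)-V_1u\quad\text{in }\R^2. \label{glue}
\end{equation}

\medskip
\noindent\textit{Step 2: the size of $d$.}
By Lemma \ref{liouville}, the number
\[
\delta=\inf\{\|k\|_W:k\in Z^2,\ \sP k=d\}
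\]
is finite. For any $k$ with $\sP k=d$, equation (\ref{glue}) reads
\begin{equation}
\pa\pb d=\sD f,\qquad f=s^2-s^1+K^2(g+k)-K^1g\in(Z\cap L^1)^2. \label{fdef}
\end{equation}
By (\ref{K2}), (\ref{K3}) and the bound on $g$,
\[
\|f\|_W\le CN+\tfrac12\|k\|_W,\qquad
\left|\int f_1\right|\le C\tau^{-1/4}N+CN(N+\|k\|_W).
\]
Lemma \ref{liouville} and (\ref{kappa}) give $\delta\le\|f\|_W+C\tau^{1/4}|\int f_1|$. Taking the infimum over $k$, we find an absolute constant $C_1$ such that
\[
\delta\le C_1N+\tfrac12\delta+C_1\tau^{1/4}N(N+\delta).
\]
Hence $\delta\le CN$, provided that
\begin{equation}
C_1\tau^{1/4}N\le\tfrac14. \label{good}
\end{equation}

\medskip
\noindent\textit{Step 3: testing against $h$.}
As $h$ is harmonic and $d$ has compact support, $\langle\pa\pb d,h\rangle=0$. So (\ref{fdef}) yields
\[
\langle Ve^\Phi,h\rangle=\langle\sD K^2(g+k),h\rangle-\langle\sD K^1g,h\rangle.
\]
We apply (\ref{mainterm}) on the left, and (\ref{flux}) and (\ref{K2}) on the right. Taking the infimum over $k$ again, we obtain
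\[
|(U(t)\Ca V)(z_0)|\le C\tau N(N+\delta).
\]
If (\ref{good}) holds, the right hand side is at most $C\tau N^2$. If it fails, then $\tau N^2\ge(4C_1)^{-2}$. In both cases
\begin{equation}
\min\left(1,|(U(t)\Ca V)(z_0)|\right)\le C\tau N^2. \label{key}
\end{equation}

\medskip
\noindent\textit{Step 4: the limit $t\to0$.}
The Fourier transform of $U(t)\Ca V-\Ca V$ is bounded by $C\min(t|\xi|,|\xi|^{-1})|\mathcal FV|$, and $V\in H^{-1}$. By dominated convergence, $U(t)\Ca V-\Ca V\to0$ in $L^2$. We integrate (\ref{key}) over $\D_1$ and use (\ref{Nav}):
\[
\int_{\D_1}\min(1,|\Ca V|)\le C\varepsilon^2.
\]
Since $\varepsilon$ is arbitrary, $\Ca V=0$ in $\D_1$. Thus $V=\pb\Ca V$ vanishes in $\D_1$, which contains its support. Hence $q_1=q_2$. \qed

\section{Proof of the further uniqueness results}
\subsection{Proof of Corollary \ref{classes}}
It suffices to show that each type of term has relative bound zero. Bounded functions have this property, and it is preserved under limits in $\|\cdot\|_{op}$.

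For (1), Trudinger's inequality bounds $uv$ in $\exp L$ on a fixed disc by a constant times $\|u\|_{H^1}\|v\|_{H^1}$. So the $L\log L$ norm controls $\|\cdot\|_{op}$ for functions supported in that disc. Bounded functions are dense in $L\log L$.

For (2), the inequalities of Sobolev and H\"older give $\|uv\|_{W^{1,r'}}\le C_r\|u\|_{H^1}\|v\|_{H^1}$, where $r'=r/(r-1)<2$. So the $W^{-1,r}$ norm controls $\|\cdot\|_{op}$, and mollifications converge in this norm. If $s>-1$, then $H^s\subset W^{-1,r}$ for some $r>2$.

For (3), it is a standard fact that Kato class measures have relative bound zero; see \cite{BEKS}. \qed

\subsection{Proof of Theorem \ref{cond}}
Constants may now depend on $\Omega$ and $\gamma_j$. We again assume $\overline\Omega\subset\D_1$.

\medskip
\noindent\textit{Step 1: boundary values.}
We use concentrating boundary data, in the spirit of \cite{Br}. For almost every $P\in\pa\Omega$, the traces $\gamma_j(P)$ satisfy
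\[
r^{-2}\int_{\Omega\cap\{|z-P|<r\}}|\gamma_j-\gamma_j(P)|\to0\qquad(r\to0).
\]
Fix such a $P$. Take $P_r$ on the axis of an exterior cone at $P$, with $|P_r-P|=r$, and put $w_r=r/(z-P_r)$. This function is harmonic in $\Omega$, where $|\nabla w_r|$ is comparable to $r(r+|z-P|)^{-2}$. Hence $\|\nabla w_r\|_{L^2(\Omega)}$ is comparable to $1$. Since $\gamma_j$ is bounded, we also have $\|(\gamma_j-\gamma_j(P))\nabla w_r\|_{L^2(\Omega)}\to0$.

Let $w_r+e_r$, with $e_r\in H^1_0(\Omega)$, solve the equation for $\gamma_j$. Then
\[
\int_\Omega\gamma_j|\nabla e_r|^2=-\int_\Omega(\gamma_j-\gamma_j(P))\nabla w_r\cdot\nabla\bar e_r,
\]
so $\nabla e_r\to0$ in $L^2$. Therefore
\[
\langle\Lambda_{\gamma_j}w_r,\bar w_r\rangle=\gamma_j(P)\|\nabla w_r\|_{L^2(\Omega)}^2+o(1),
\]
and $\gamma_1,\gamma_2$ have the same trace.

Extend $\gamma_1$ to the plane so that $\gamma_1-1\in H^1$ has compact support. Composing with the projection onto a suitable compact convex subset of the right half plane, we keep it bounded, with real part bounded below. Extend $\gamma_2$ by $\gamma_1$ outside $\Omega$. Then $\omega_j=\frac12\log\gamma_j\in H^1\cap L^\infty$ has compact support. Put $a_j=-\pa\omega_j$ and $b_j=-\pb\omega_j$.

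\medskip
\noindent\textit{Step 2: a first order system.}
In this step and the next we omit the index $j$. Following \cite{BU}, for $u\in H^1_{loc}$ we set $\Psi=e^\omega(\pa u,\pb u)$. Equality of mixed derivatives and the equation $\operatorname{div}(\gamma\nabla u)=0$ read
\begin{equation}
\pb(e^{-\omega}\Psi_1)=\pa(e^{-\omega}\Psi_2),\qquad\pb(e^\omega\Psi_1)=-\pa(e^\omega\Psi_2). \label{divcurl}
\end{equation}
Testing these against $e^{\omega}\phi$ and $e^{-\omega}\phi$ respectively, with $\phi\in C_0^\infty$, we get
\begin{equation}
\pb\Psi_1=a\Psi_2,\qquad\pa\Psi_2=b\Psi_1. \label{dirac}
\end{equation}
Conversely, an $L^4_{loc}$ solution of (\ref{dirac}) lies in $W^{1,4/3}_{loc}$ and satisfies (\ref{divcurl}) by the product rule. So it comes from a solution $u\in H^1_{loc}(\R^2)$.

We also need that $\Psi\in L^4_{loc}$ for every solution $u\in H^1_{loc}$. Weak solutions of uniformly elliptic systems with bounded coefficients have gradients in $L^p_{loc}$ for some $p>2$ \cite[Chapter V]{G}, so $\Psi\in L^p_{loc}$. For a disc $B$ and $\zeta\in C_0^\infty(B)$,
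\[
\zeta\Psi_1=\Ca(1_Ba\,\zeta\Psi_2)+\Ca(\Psi_1\pb\zeta),\qquad
\zeta\Psi_2=\Cb(1_Bb\,\zeta\Psi_1)+\Cb(\Psi_2\pa\zeta).
\]
The last terms lie in $L^p\cap L^4$. By the Hardy--Littlewood--Sobolev inequality, $\|\Ca(1_Baf)\|_r\le C_r\|a\|_{L^2(B)}\|f\|_r$ for $2<r<\infty$, and similarly for $\Cb$ and $b$. For small $B$ the system is thus a contraction both in $L^p$ and in $L^p\cap L^4$. Hence $\zeta\Psi\in L^4$.

\medskip
\noindent\textit{Step 3: exponential solutions.}
Write $\Psi=(e^\Phi m_1,e^{\bar\Phi}m_2)$. For $m_1-1,m_2\in L^4$, Liouville's theorem shows that (\ref{dirac}) is equivalent to
\begin{equation}
m_1=1+\Ca(\bar Eam_2),\qquad m_2=\Cb(Ebm_1), \label{msys}
\end{equation}
and then $m_1-1,m_2\in\dot H^{1/2}$.

We claim that the operators $v\mapsto\Ca(\bar Eav)$ and $v\mapsto\Cb(Ebv)$ have norm $o(1)$ on $\dot H^{1/2}$ as $\tau\to\infty$, uniformly in $z_0$. By conjugation it suffices to treat the second. Its norm is at most
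\[
C\sup\left\{\left|\int Ebvw\right|:\|v\|_{\dot H^{1/2}},\|w\|_{\dot H^{1/2}}\le1\right\}\le C\|b\|_2,
\]
so we may assume $b\in C_0^\infty$. Then the products $bvw$ form a precompact subset of $L^1$, by Rellich's theorem. For a Schwartz function $f$, (\ref{fact}) gives $|\int Ef|\le C\tau^{-1}\|\mathcal Ff\|_1$. By density, $\sup_{z_0}|\int Ef|\to0$ uniformly on precompact subsets of $L^1$. This proves the claim.

For large $\tau$, the system (\ref{msys}) therefore has a unique solution, and
\[
\|m_2\|_{\dot H^{1/2}}\le C\|Eb\|_W,\qquad\|m_1-1\|_{\dot H^{1/2}}\le o(1)\|Eb\|_W.
\]
Since $\pa m_2=Eb+Eb(m_1-1)$, we get from (\ref{fact})
\begin{equation}
\left|\frac\tau\pi\int\pa m_2-(U(t)b)(z_0)\right|\le o(1)\,\tau\|Eb\|_W^2. \label{diracerr}
\end{equation}

\medskip
\noindent\textit{Step 4: conclusion.}
Take the solution $m$ of (\ref{msys}) for $\gamma_1$, and the corresponding $u$. In $\Omega$, replace $u$ by the solution for $\gamma_2$ with the same boundary values. Since $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, the result solves the equation for $\gamma_2$ in the plane.

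By Step 2, the associated pair $\tilde m$ is in $L^4_{loc}$, and it equals $m$ outside $\overline\Omega$. So $\tilde m$ is the solution of (\ref{msys}) for $\gamma_2$, and $\int\pa(m_2-\tilde m_2)=0$. By (\ref{diracerr}) and Lemma \ref{average},
\[
\|U(t)(b_1-b_2)\|_{L^1(\D_1)}\to0\qquad(t\to0).
\]
On the other hand, $U(t)(b_1-b_2)\to b_1-b_2$ in $L^2$. Thus $\pb(\omega_1-\omega_2)=0$ in $\D_1$. As $\omega_1-\omega_2$ is supported in $\overline\Omega\subset\D_1$, it vanishes, and $\gamma_1=\gamma_2$. \qed

\begin{thebibliography}{99}
\bibitem{AFR} K. Astala, D. Faraco and K. M. Rogers, \emph{Unbounded potential recovery in the plane}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{AP} K. Astala and L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. 163 (2006).
\bibitem{BIY} E. Bl\aa sten, O. Yu. Imanuvilov and M. Yamamoto, \emph{Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials}, Inverse Probl. Imaging 9 (2015).
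\bibitem{BTW} E. Bl\aa sten, L. Tzou and J.-N. Wang, \emph{Uniqueness for the inverse boundary value problem with singular potentials in 2D}, Math. Z. 295 (2020).
\bibitem{BEKS} J. F. Brasche, P. Exner, Yu. A. Kuperin and P. \v Seba, \emph{Schr\"odinger operators with singular interactions}, J. Math. Anal. Appl. 184 (1994).
\bibitem{Br} R. M. Brown, \emph{Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result}, J. Inverse Ill-Posed Probl. 9 (2001).
\bibitem{BU} R. M. Brown and G. Uhlmann, \emph{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. Partial Differential Equations 22 (1997).
\bibitem{Bu} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008).
\bibitem{CW} T. Cazenave and F. B. Weissler, \emph{Asymptotically self-similar global solutions of the nonlinear Schr\"odinger and heat equations}, Math. Z. 228 (1998).
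\bibitem{F} E. Francini, \emph{Recovering a complex coefficient in a planar domain from the Dirichlet-to-Neumann map}, Inverse Problems 16 (2000).
\bibitem{G} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.
\bibitem{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013).
\bibitem{H} R. Hyakuna, \emph{Well-posedness for the 1D cubic nonlinear Schr\"odinger equation in $L^p$, $p>2$}, arXiv:2204.06202.
\bibitem{LTV} E. Lakshtanov, J. Tejero and B. Vainberg, \emph{Uniqueness in the inverse conductivity problem for complex-valued Lipschitz conductivities in the plane}, SIAM J. Math. Anal. 49 (2017).
\bibitem{LV} E. Lakshtanov and B. Vainberg, \emph{Recovery of $L^p$-potential in the plane}, J. Inverse Ill-Posed Probl. 25 (2017).
\bibitem{MV} V. G. Maz'ya and I. E. Verbitsky, \emph{The Schr\"odinger operator on the energy space: boundedness and compactness criteria}, Acta Math. 188 (2002).
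\bibitem{N} A. Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. 143 (1996).
\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. 220 (2020).
\bibitem{Z} Y. Zhou, \emph{Cauchy problem of nonlinear Schr\"odinger equation with initial data in Sobolev space $W^{s,p}$ for $p<2$}, Trans. Amer. Math. Soc. 362 (2010).
\end{thebibliography}
\end{document}
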